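\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remnonum}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}

\title{Soliton resolution for locally perturbed defocusing\\ nonlinear Schr\"odinger equations with nonzero background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The defocusing nonlinear Schr\"odinger (NLS) equation with nonzero background is perturbed on a bounded interval by a potential and an inhomogeneous nonlinearity, both of arbitrary size. We prove that every finite energy solution resolves as $t\to\infty$, uniformly on the whole line, into a stationary state and at most countably many dark solitons. This holds for every such potential when the localized nonlinearity is generic, and it holds for the Gross--Pitaevskii equation with any monotone step potential. The proof rests on a resolution theorem for the cubic equation in a quarter plane which assumes no boundary condition.
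\end{abstract}

\section{Introduction and statement of main results}

This paper concerns the large time behavior of the solutions of
\begin{gather}
iq_t+q_{xx}-2\big(|q|^2-n(x)\big)q=G(x,|q|^2)\,q, \label{eq}\\
q(x,0)=q_0(x),\qquad E(q_0):=\int_\R |q_0'|^2+(|q_0|^2-n)^2\,dx<\infty. \label{data}
\end{gather}
We fix $R>0$. The function $n\in L^\infty(\R)$ is real and equals a constant $n_\pm>0$ for $\pm x\ge R$. The function $G$ belongs to the Fr\'echet space $\mathcal G$ of real smooth functions on $\R\times[0,\infty)$ which vanish for $|x|\ge R$ and are bounded together with all their derivatives. The solution is global and $E(q(t))$ is bounded; see Appendix~\ref{app}.

\begin{remnonum}
For $G=0$, \eqref{eq} is the Gross--Pitaevskii equation for a condensate in the external potential $-2n(x)$. If also $n\equiv1$, it is the equation
\begin{equation}\label{nls}
iq_t+q_{xx}-2(|q|^2-1)q=0
\end{equation}
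integrated by Zakharov and Shabat \cite{ZS}. For general $n$ and $G$ there is no inverse scattering transform, and the spectrum of the Lax operator of \eqref{nls} is not conserved.
\end{remnonum}

Each side of the perturbation carries a family of dark solitons. For $\lambda^2<n_\pm$ put
\[
\sol_\pm(x;\lambda)=n_\pm^{-1/2}\big(\kappa\tanh(\kappa x)+i\lambda\big),\qquad \kappa=(n_\pm-\lambda^2)^{1/2}.
\]
Then $n_\pm^{1/2}\sol_\pm(x-2\lambda t;\lambda)$ solves \eqref{eq} for $\pm x>R$. The soliton with $\lambda=0$ is called black. We drop the subscript when the background is $1$. A \emph{stationary state} is a real, time independent solution of \eqref{eq} with finite energy. The soliton resolution conjecture predicts that these objects, together with dispersing radiation, account for all solutions.

For the integrable equation \eqref{nls}, asymptotics along soliton trajectories were found by Vartanian \cite{V}. Cuccagna and Jenkins \cite{CJ} proved resolution, and asymptotic stability of $N$--solitons, in closed subsectors of $|x|<2t$ for data with four derivatives and four moments. Wang and Fan \cite{WF1,WF2} treated the exterior and the Painlev\'e regions, again in weighted spaces. In the energy space, asymptotic stability of one soliton is due to B\'ethuel, Gravejat and Smets \cite{BGS,GS}. See \cite{KM,HM} for later proofs; \cite{HM} also surveys the recent results near solitons and well prepared chains for other nonlinearities. In the presence of a potential, \cite{PK,ILR} study the existence and stability of stationary solitons.

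Two obstacles are singled out in \cite{CJ}. Data which only have finite energy may produce infinitely many solitons, and the method depends on exact integrability. For the second, \cite{CJ} suggests an analogue of the perturbation theory of Deift and Zhou \cite{DZ}, which treats small perturbations of an equation without solitons. We overcome both obstacles for perturbations which are localized in space, with no smallness of either the data or the perturbation.

\subsection{Results}

We say that a solution $q$ \emph{resolves with core $u$}, where $u$ is a stationary state, if
\begin{equation}\label{res}
\lim_{t\to\infty}\ \sup_{x\in\R}\Big|q(x,t)-e^{i\vartheta(x,t)}\,u(x)\prod_{j\le N(t)}\sol_{\epsilon_j}\big(x-x_j(t);\lambda_j\big)\Big|=0
\end{equation}
for a real function $\vartheta$ with $\|\vartheta_x(\cdot,t)\|_{L^\infty}\to0$ and an at most countable, possibly empty, family of signs $\epsilon_j$, parameters $\lambda_j$ and positions $x_j(t)$ with the following properties.
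\begin{enumerate}
\item $\epsilon_jx_j(t)\to\infty$, $x_j(t)/t\to2\lambda_j$, and $|x_j(t)-x_l(t)|\to\infty$ for $j\ne l$.
\item The nonzero $\lambda_j$ are distinct, and for them $x_j(t)=2\lambda_jt+O(t^{1/2})$.
\item $\frac83\sum_j\kappa_j^3\le\sup_tE(q(t))$. The integer $N(t)$ is nondecreasing and tends to the cardinality of the family.
\end{enumerate}

\begin{theorem}\label{generic}
For every $n$ as above there is a dense $G_\delta$ set $\mathcal G_n\subset\mathcal G$ such that, if $G\in\mathcal G_n$, every solution of \eqref{eq}--\eqref{data} resolves with some core.
\end{theorem}

For the Gross--Pitaevskii equation with a step of any height and any monotone shape, no genericity is needed and the core can be identified.

\begin{theorem}\label{step}
Let $G=0$, and let $n$ be monotone and not constant. Then \eqref{eq} has a positive stationary state $\varphi$, and every solution of \eqref{eq}--\eqref{data} resolves with core $\varphi$.
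\end{theorem}

Both results use the next theorem. After scaling it applies on both sides of \emph{every} perturbation $(n,G)$, and to every boundary value problem for \eqref{nls} in which the energy stays bounded.

\begin{theorem}\label{quarter}
Let $q$ solve \eqref{nls} in the sense of distributions for $x,t>0$, with
\[
\sup_{t\ge0}\int_0^\infty|q_x|^2+(|q|^2-1)^2\,dx\le E.
\]
There are a set $\Lambda\subset(0,1)$ with $\frac83\sum_{\lambda\in\Lambda}(1-\lambda^2)^{3/2}\le E$ and functions $x_\lambda(t)=2\lambda t+O(t^{1/2})$, $\lambda\in\Lambda$, with the following property. If $x_k,t_k\to\infty$, every locally uniform limit point of $q(x_k+\cdot,t_k)$ is, up to a constant phase,
\begin{enumerate}
\item[(i)] $\sol(\cdot\,;\lambda)$, if $x_k=x_\lambda(t_k)$;
\item[(ii)] either $1$ or a translate of $\tanh$, if $|x_k-x_\lambda(t_k)|\to\infty$ for all $\lambda\in\Lambda$. The second alternative requires $x_k/t_k\to0$ along the subsequence.
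\end{enumerate}
\end{theorem}

\begin{remark}
The supremum in \eqref{res} includes the sonic lines and the supersonic region, and $q$ is allowed to vanish. A variable phase $\vartheta$ is needed because a function of finite energy need not have limits as $x\to\pm\infty$.
\end{remark}

\begin{remark}
We obtain no rate in \eqref{res} and no profile for the radiation. For a prescribed non-monotone $n$ with $G=0$, Theorem~\ref{quarter} describes the solution far from the origin, but we do not claim that the part left behind becomes stationary.
\end{remark}

Several of our tools have known antecedents. That limit points tend to be reflectionless is the theorem of Remling \cite{R}, based on Breimesser--Pearson \cite{BP}; see \cite{Ko} for the KdV flow. Those arguments use a monotonicity of transfer matrices which fails here, and Lemma~\ref{refl} replaces them. The Hardy space bound in that lemma also appears in Chen's study \cite{Ch} of the zero background equation. The use of the Schwarz lemma for reflectionless Dirac potentials goes back to \cite{RZ}. Lemma~\ref{formula} is a local form of the renormalized transmission coefficient of Koch and Liao \cite{KL}, and Lemma~\ref{boundary}(a) follows Deift--Killip \cite{DK}. That a nonlinearity forces a localized oscillation to radiate is the principle behind \cite{Si,KK}. Division by a ground state is the device of \cite{LM}.

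\section{Plan of the proof}

Outside $[-R,R]$ the Lax pair of \eqref{nls} is available, and so is its Weyl solution at $x=+\infty$. Section~\ref{weyl} estimates this solution in terms of the energy alone.

The Weyl solution at $x=-\infty$ is destroyed by the perturbation. In Section~\ref{far} we replace it by a solution of the $t$--part of the Lax pair along a ray. With the two solutions we show that limits of translates of $q$ are reflectionless, first for large spectral parameter and then, by a bootstrap on the amplitude, on the whole continuous spectrum. The same construction in the spectral gap locates the solitons and gives Theorem~\ref{quarter}.

Section~\ref{near} treats what remains near the origin. These limits emit no radiation. For Theorem~\ref{generic} we show that an arbitrarily small change of $G$ makes any oscillating density radiate. For Theorem~\ref{step} we combine a Morawetz identity with a trace formula which shows that no net momentum is exchanged with infinity.

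\section{Weyl functions}\label{weyl}

In this section $q$ solves \eqref{nls} on $[0,\infty)^2$, on $[0,\infty)\times\R$, or on $\R^2$. Points are denoted $X=(x,t)$. We write
\[
\rho=|q|^2,\qquad \eta=\rho-1,\qquad J=\Im(\bar qq_x),\qquad e=|q_x|^2+\eta^2,
\]
and assume $\sup_t\int e\,dx\le E$. Then $|q|\le C(E)$ and $q_t$ is bounded in $H^{-1}$, so $q$ is uniformly H\"older continuous. Translates of $q$ are therefore locally uniformly precompact, and their limits are solutions with the same energy bound. The same is true for \eqref{eq}.

\subsection{The Lax pair}

With $\sigma_1,\sigma_3$ the Pauli matrices, \eqref{nls} is the compatibility condition of
\begin{equation}\label{lax}
v_x=Uv,\quad v_t=Bv,\qquad U=i\sigma_3(Q-\lambda),\quad B=-2\lambda U+i\eta\sigma_3+Q_x,\quad Q=\begin{pmatrix}0&\bar q\\ q&0\end{pmatrix}.
\end{equation}
The first equation is $Lv=\lambda v$ for $L=i\sigma_3\partial_x+Q$.

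\begin{lemma}\label{transfer}
The system \eqref{lax} has a unique continuous solution with a prescribed value at one point. It is entire in $\lambda$ and solves the $t$--equation on almost every vertical line. For bounded $\lambda$ and $|X-X'|\le1$ we have $|v(X')|\le C|v(X)|$. The solutions converge locally uniformly when the potentials do so with bounded energy.
\end{lemma}

\begin{proof}
Mollify $U$ and $B$ in $(x,t)$. The curvature $K^\varepsilon=U^\varepsilon_t-B^\varepsilon_x+[U^\varepsilon,B^\varepsilon]$ equals $[U^\varepsilon,B^\varepsilon]-[U,B]^\varepsilon$ and tends to zero in $L^2_{loc}$. Along a subsequence, $B^\varepsilon\to B$ in $L^1_{loc}$ on almost every vertical line. Solve the mollified $t$--equation on such a line and extend by the mollified $x$--equation. The defect $r=v_t-B^\varepsilon v$ satisfies $r_x=U^\varepsilon r+K^\varepsilon v$, so the limit solves \eqref{lax}. Uniqueness holds because the determinant of two solutions is constant. Each unit square is crossed by a vertical line with $\int|q_x|\,dt\le C$, which gives the bound. Locally $v_x\in L^\infty$ and $v_t\in L^\infty_tL^2_x$, so solutions are equicontinuous, and uniqueness identifies their limits.
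\end{proof}

If $v$ is a solution at $\lambda$, then $\sigma_1\bar v$ is a solution at $\bar\lambda$. Thus $v^*\sigma_3v'$ is constant for two solutions $v,v'$ at real $\lambda$. The form $[v]=|v_1|^2-|v_2|^2$ satisfies
\begin{equation}\label{form}
d[v]=2\Im\lambda\,\big(|v|^2dx-v^*(4\Re\lambda-2Q)v\,dt\big).
\end{equation}
For $\lambda\in\C^+$, Weyl theory gives a solution $\psi^+$, unique up to a factor, which is square integrable as $x\to+\infty$. By Lemma~\ref{transfer} this property does not depend on $t$. We have
\begin{equation}\label{mass}
[\psi^+](x,t)=-2\Im\lambda\int_x^\infty|\psi^+|^2,
\end{equation}
and any solution with $[v]\le0$ for all large $x$ is a multiple of $\psi^+$. Hence the analytic function $f(X,\lambda)=\psi^+_1/\psi^+_2$ is continuous under locally uniform limits of potentials, and
\begin{equation}\label{ric}
f_x=-2i\lambda f+i\bar q+iqf^2,\qquad 1-|f|^2\ge c\Im\lambda\ \text{ for bounded }\lambda.
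\end{equation}
On $\R^2$ there is likewise a left Weyl solution, characterized by $[v]\ge0$ on a whole horizontal line. The reflection $v\mapsto\sigma_3v(-x,t,-\lambda)$ transfers our statements to it.

\subsection{The size of the Weyl solution}

Let $\zeta=\sqrt{\lambda^2-1}\sim\lambda$ and $z=\lambda+\zeta$, so that $1/z=\lambda-\zeta$. In $\C^+$ we have $|z|>1$ and $\Im\zeta\ge\Im\lambda$. We call $\R\setminus[-1,1]$ the \emph{bands} and $(-1,1)$ the \emph{gap}. On the gap $\zeta=i\kappa$, with $\kappa=\sqrt{1-\lambda^2}$.

Local conservation of mass and momentum defines real functions $M,P$ by
\[
dM=\eta\,dx-2J\,dt,\qquad dP=J\,dx-\big(2|q_x|^2+2\eta+\eta^2-\tfrac12\eta_{xx}\big)dt.
\]
A smooth average of $M$ or $P$ over $[x,x+\ell]$, $\ell\ge1$, differs from the value at $x$ by $O(\ell^{1/2})$ and has time derivative $O(\ell^{-1/2})$. Taking $\ell=1+|X-X'|$ gives
\begin{equation}\label{MP}
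|M(X)-M(X')|+|P(X)-P(X')|\le C(1+|X-X'|)^{1/2}.
\end{equation}

\begin{lemma}\label{formula}
For $\lambda\in\C^+$ put $h=f-\bar q/z$ and $\mathcal N=q_xh+i(qh+\eta/z)^2$. Then
$|h|^2\le E/(|z|^2\Im\lambda)$, $\ \|\mathcal N\|_{L^1_x}\le C(\Im\lambda)^{-2}$, and up to a function of $\lambda$ alone
\begin{equation}\label{log}
\log\psi_2^+=i\zeta(x-2\lambda t)-\frac i{2\zeta}\Big(M+\frac Pz\Big)+\mathcal R,\qquad
\mathcal R=\frac1{2\zeta}\Big(qh+\frac\eta{2z}+\int_x^\infty\mathcal N\Big).
\end{equation}
\end{lemma}

\begin{proof}
The $x$--equation gives $(\partial_x+i\zeta)(h\psi_2^+)=(i\eta\psi_1^+-\bar q_x\psi_2^+)/z$. Integrate from $+\infty$, and use the Cauchy--Schwarz inequality and \eqref{mass}:
\[
|h(x)|^2\le\frac1{2|z|^2\Im\lambda}\int_x^\infty \exp\big(-2(s-x)\Im\zeta\big)\,e(s)\,ds.
\]
This gives the pointwise bound, $h\to0$ as $x\to\infty$, and $\|h\|_{L^2}\le E^{1/2}/(|z|\Im\lambda)$. The bound on $\mathcal N$ follows. The same equation yields
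\[
(\log\psi_2^+)_x=i\zeta-i\Big(qh+\frac\eta z\Big),\qquad
2i\zeta\Big(qh+\frac\eta z\Big)=i\Big(\eta+\frac Jz\Big)+\mathcal N-\Big(qh+\frac\eta{2z}\Big)_x.
\]
So the difference of the two sides of \eqref{log} is independent of $x$.

To compare two times, let $x\to\infty$. Along a subsequence the translates of $q$ tend to a solution of zero energy, which is a constant of modulus one. For that constant, $(\bar q/z,1)^T$ is an eigenvector of $B$ with eigenvalue $-2i\lambda\zeta$. The time increments of $M$, $P$ and $\mathcal R$ tend to zero. By Lemma~\ref{transfer}, the difference is independent of $t$ as well.
\end{proof}

A \emph{thin triangle} is an isosceles triangle in $\C^+$ with base on $\R$ and base angles $\pi/8$. Together with its mirror image it forms a \emph{thin rhombus}. In either domain let $\omega$ be harmonic measure at a fixed interior point. The part of the slanted sides where $|\Im\lambda|<\varepsilon$ has measure $O(\varepsilon^4)$. Thus $|\Im\lambda|^{-2}$ is $\omega$--integrable on those sides.

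\begin{lemma}\label{boundary}
The following hold uniformly in $X$, with $C$ depending on $E$ and $I$.
\begin{enumerate}
\item[(a)] If $I$ is a compact interval in the bands, $\int_I-\log(1-|f(X,s)|^2)\,ds\le C$.
\item[(b)] $f$ continues analytically across the gap, where $|f|=1$ and $\arg f$ is increasing. Its variation on a compact interval $I$ of the gap is at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At the fixed time, replace $q$ by $q(Y)/|q(Y)|$ beyond $Y+1$, interpolating linearly on $[Y,Y+1]$. For large $Y$ the energy is at most $E+1$. The new Weyl solution, normalized by $\psi_2^+(x')=e^{i\zeta(x'-x)}$ for $x'>Y+1$, is continuous up to the bands, where $[\psi^+]=-(1-z^{-2})$. The fixed time part of Lemma~\ref{formula} shows that at $X$
\[
2\Re\mathcal R=\log(1-z^{-2})-\log(1-|f|^2)\quad\text{on the bands.}
\]
Take a thin triangle whose closed base lies in a band and contains $I$ in its interior. There $|\mathcal R|\le C(\Im\lambda)^{-2}$, so the mean value property of $\Re\mathcal R$ proves (a) for the truncated potential. As $Y\to\infty$ the functions $f$ converge in $\C^+$, hence weakly on $\R$. The integrand is convex in $f$, so the bound persists.

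(b) Consider $L$ on $[x,\infty)$ with the boundary condition $v_1=v_2$. If $v(x)=0$, then $\|Lv\|^2\ge\int|v_x|^2+(1-|\eta|-|q_x|)|v|^2$. The Birman--Schwinger principle, with the Hilbert--Schmidt norm, bounds the dimension of the spectral subspace of $[-b,b]$, $b<1$, by $1+C_bE$. The Weyl function $i(1+f)/(1-f)$ is therefore meromorphic, real and increasing on the gap, with a bounded number of poles in $I$.
\end{proof}

\subsection{Pairs of solutions}

Let $D\subset\C^+$ be open and let $\mathcal S$ be a set of points containing a base point $X_0$. A \emph{partner} on $\mathcal S\times D$ is a solution $\psi^-$, analytic in $\lambda\in D$, such that
\[
\psi^-=\beta\binom1g,\qquad |g|\le1\text{ on }\mathcal S\times D,\qquad\beta(X_0)=1.
\]
We normalize $\psi^+=\alpha(f,1)^T$ by $\alpha(X_0)=1$. A partner is \emph{regular} at a point $\lambda_0$ of the gap if $D$ contains the upper half of a disc about $\lambda_0$ and $g(X_0,\cdot)$ continues analytically across the diameter, with modulus one there. On $\R^2$ the left Weyl solution is a partner, regular on the whole gap.

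The Wronskian $\alpha\beta(1-fg)$ is independent of $X$. The function
\[
a=\frac{1+fg}{1-fg}\qquad\text{satisfies}\qquad \Re a=\frac{1-|fg|^2}{|1-fg|^2}>0,
\]
and by \eqref{ric} it is bounded on $\mathcal S$ for each fixed $\lambda\in D$. Put $X-X_0=(x',t')$ and $\Phi=\zeta(x'-2\lambda t')$. From \eqref{ric}--\eqref{log}, for $X\in\mathcal S$ and bounded $\lambda\in D$ away from $\pm1$,
\begin{equation}\label{ab}
\big|\log|\alpha|+\Im\Phi\big|+\big|\log|\beta|-\Im\Phi\big|\le C|X-X_0|^{1/2}+C(\Im\lambda)^{-2}.
\end{equation}
Near a compact interval of the bands the term $|X-X_0|^{1/2}$ gains a factor $\Im\lambda$, since $\zeta$ and $z$ are real there.

\begin{lemma}\label{gap}
Let $\psi^-$ be regular at $\lambda_0$. For $X\in\mathcal S$,
\begin{equation}\label{decay}
|\psi^\pm(X,\lambda_0)|\le C\exp\big(\mp\kappa(x'-2\lambda_0t')+C|X-X_0|^{1/2}\big).
\end{equation}
Near $\lambda_0$ the boundary measure $\mu_X$ of $\pi^{-1}\Re a(X,\cdot)$ is carried by the zeros of the Wronskian, which are isolated. If $\lambda_0$ is a zero, then
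\begin{equation}\label{atom}
\mu_X(\{\lambda_0\})=\frac{|\psi^+(X,\lambda_0)|^2}m,\qquad
m=\int_x^\infty|\psi^+|^2+\tfrac12|\psi^+(X)|^2\,\partial_\lambda\arg g(X),
\end{equation}
where $m$ is independent of $X$ and $\partial_\lambda\arg g\ge0$. For the left Weyl solution on $\R^2$, the zeros are the eigenvalues of $L$ and $m=\int_\R|\psi^+|^2$.
\end{lemma}

\begin{proof}
Continue $\zeta$ across the gap. The functions $\log|\psi^\pm|\pm\Im\Phi$ are subharmonic near $\lambda_0$. They are bounded above by the right side of \eqref{ab} in $\C^+$ and, by the symmetry $v\mapsto\sigma_1\bar v$, also in $\C^-$. The maximum principle in a thin rhombus gives \eqref{decay}, and the corresponding bound uniformly near $\lambda_0$.

We may therefore divide \eqref{mass} by $\Im\lambda$ and pass to the limit, obtaining $|\psi^+|^2\partial_\lambda\arg f=2\int_x^\infty|\psi^+|^2$. On the gap write $fg=e^{i\Theta}$. Then $a=i\cot(\Theta/2)$, and $\mu_X$ has mass $2/\Theta'$ wherever $fg=1$. At such a point $\psi^-=c\psi^+$, and the derivative of the Wronskian has modulus $|c|\,|\psi^+|^2\Theta'/2=|c|m$. So $m$ is constant. The last assertion follows by reflection.
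\end{proof}

\section{The long time analysis away from the perturbation}\label{far}

Let $q$ be as in Theorem~\ref{quarter}. A \emph{far limit} is a limit on $\R^2$ of translates $q(X_k+\cdot)$ with $x_k,t_k\to\infty$. A \emph{near limit} is a limit on $[0,\infty)\times\R$ of $q(\cdot,t_k+\cdot)$ with $t_k\to\infty$.

\subsection{Step 1: a substitute for the left Weyl solution}

Consider a ray $\Gamma(t)=\Gamma(0)+t(\xi,1)$, $t\ge0$, in the quarter plane, with $\xi\ge0$. We call it \emph{monotone on $D$} if there are a sign $\epsilon$ and $T_0\ge0$ such that
\[
\epsilon\big([v](\Gamma(t'))-[v](\Gamma(t))\big)\ge0\qquad\text{for }t'\ge t+T_0,
\]
for all solutions $v$ and all $\lambda\in D$. Let $X_0=\Gamma(T_0)$, and let $\mathcal S$ consist of the points $\Gamma(t)+(s,0)$ with $t\ge T_0$, $s\ge0$.

By \eqref{form}, a vertical ray on which $|q|\le2b$ is monotone, with $T_0=0$, on each of the sets
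\[
D_\pm^b=\{\lambda\in\C^+:\pm\Re\lambda>b\}.
\]
We say that $D$ \emph{borders} a real point if it contains the upper half of a disc about that point.

\begin{lemma}\label{partner}
If $\Gamma$ is monotone on $D$, there is a partner on $\mathcal S\times D$. It is regular at the gap points which $D$ borders, and $\log(1-|g(X_0,\cdot)|^2)$ is integrable near the band points which $D$ borders.
\end{lemma}

\begin{proof}
Let $v^\tau$ be the solution with $v^\tau(\Gamma(\tau))=(1,1/z)^T$, and put $g^\tau=v^\tau_2/v^\tau_1$. By \eqref{form}, positivity of $[v]$ propagates to the right. If $\epsilon=1$ we take $g=g^0$. If $\epsilon=-1$, then $|g^\tau|<1$ on and to the right of $\Gamma(t)$ for $t\le\tau-T_0$. We let $g(X_0,\cdot)$ be a limit point of $g^\tau(X_0,\cdot)$ as $\tau\to\infty$. In both cases we get a partner.

On the bands, $(1-|f|^2)(1-|g^\tau|^2)/|1-fg^\tau|^2$ is independent of $X$. Comparing $X_0$ with $\Gamma(\tau)$ gives
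\[
1-|g^\tau(X_0)|^2\ge\tfrac1{16}(1-z^{-2})\big(1-|f(X_0)|^2\big)\big(1-|f(\Gamma(\tau))|^2\big).
\]
Integrability follows from Lemma~\ref{boundary}(a) and convexity.

On the gap, $(1+fg^\tau)/(1-fg^\tau)$ at $X_0$ is meromorphic and purely imaginary. Its poles are the points where $f(\Gamma(\tau),\lambda)=z$. Since $\arg(f/z)$ increases, Lemma~\ref{boundary}(b) bounds their number in a compact interval, uniformly in $\tau$. Boundary measures converge weakly, so $\mu_{X_0}$ has locally finite support. Hence $a$ is meromorphic and imaginary on the gap, and $g=(a-1)/((a+1)f)$ is regular.
\end{proof}

\subsection{Step 2: limits are reflectionless}

\begin{lemma}\label{refl}
In the setting of Lemma~\ref{partner}, let $X_k\in\mathcal S$, $|X_k|\to\infty$. Suppose that $f_k=f(X_k,\cdot)$ and $g_k=g(X_k,\cdot)$ converge in $D$ to $f_\infty$ and $g_\infty$. Then $f_\infty=\bar g_\infty$ at almost every band point which $D$ borders.
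\end{lemma}

\begin{proof}
We may assume $X_k/|X_k|\to(\xi_1,\xi_2)$. The function $\zeta(\xi_1-2\lambda\xi_2)$ is real on the bands and has at most two critical points. It suffices to work in a small thin triangle in $D$ whose closed base avoids them. Suppose that the derivative is positive on the base. If it is negative, the same proof applies with $(f,\alpha)$ and $(g,\beta)$ interchanged. By \eqref{ab} and the sentence after it, for large $k$,
\begin{equation}\label{small}
\log|\alpha_k|\le-c|X_k|\Im\lambda+C(\Im\lambda)^{-2}.
\end{equation}
So $\alpha_k\to0$ inside the triangle. Each $\alpha_k$ is bounded there by Lemma~\ref{transfer}.

\emph{Identities on the base.} Give the subscript $0$ to values at $X_0$. The quantities
\[
|\alpha|^2(1-|f|^2),\qquad|\beta|^2(1-|g|^2),\qquad\alpha\beta(1-fg),\qquad\bar\alpha\beta(\bar f-g)
\]
do not depend on $X$. Hence, almost everywhere,
\begin{equation}\label{ids}
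\Delta_k:=\frac{\bar f_k-g_k}{(1-|f_k|^2)(1-f_kg_k)}=\Delta_0\alpha_k^2,\qquad
|\alpha_k|^2\frac{1-|g_0|^2}{|1-f_0g_0|^2}=\frac{1-|g_k|^2}{|1-f_kg_k|^2}\le\Re a_k.
\end{equation}
For $|c|=1$ let $p(f)=|1+cf|^2/(1-|f|^2)$, a convex function on the unit disc. Direct calculation gives
\begin{equation}\label{key}
p(f_k)=A_k+\bar c(1+cf_k)^2\Delta_k,\qquad A_k=\frac{(1+cf_k)(1+\bar cg_k)}{1-f_kg_k}.
\end{equation}
We want to pass to the weak limit in \eqref{key}. The terms are only bounded in a weighted $L^1$ space, so we first truncate them by an analytic factor.

\emph{Truncation.} Put $w=(1-|f_0|^2)(1-|g_0|^2)$ on the base and $w=\exp(-C'(\Im\lambda)^{-2})$ on the other sides, with $C'$ large. Then $\log w\in L^1(\omega)$. Let $W$ be an outer function with $|W|=w$. The functions
\[
m_k=w\big(|\alpha_k|^2+|1-f_kg_k|^{-1}\big)
\]
are bounded in $L^1(\omega)$. On the slanted sides this follows from \eqref{small} and \eqref{ric}. On the base it follows from \eqref{ids}, from $\int\Re a_k\,d\omega\le C$, and from $|1-f_kg_k|^{-1}\le2|\alpha_k|^2/(1-|f_0|^2)$.

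Let $H_k$ be analytic and real at the pole of $\omega$, with real part the Poisson integral of $m_k$. For $\delta>0$ put $O_k=(1+\delta H_k)^{-1}$. Then
\[
\Re O_k\ge0,\qquad|O_k|\le\min\{1,(\delta m_k)^{-1}\},\qquad\|1-O_k\|^2_{L^2(\omega)}\le2\int(1-\Re O_k)\,d\omega\le C\delta.
\]
Pass to a subsequence with $O_k\to O$. By Smirnov's maximum principle, $WO_k\alpha_k^2$ and $WO_k/(1-f_kg_k)$ are bounded by $1/\delta$ in the triangle. A bounded sequence of analytic functions which converges inside also converges weak-$*$ on the boundary. Therefore
\[
WO_k(1+cf_k)^2\alpha_k^2\rightharpoonup0,\qquad WO_kA_k\rightharpoonup WOA_\infty.
\]

\emph{The limit.} Let $K$ be a measurable subset of the base on which $1/w$, $\Delta_0$ and $A_\infty$ are bounded. By \eqref{ids} and \eqref{key}, $\int_KO_k\,p(f_k)\,d\omega\to\int_KOA_\infty\,d\omega$. Let $\ell\le p$ be a real affine function. Since $\Re O_k\ge0$,
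\[
\Re\int_KO_k\,p(f_k)\,d\omega\ge\int_K\ell(f_k)\,d\omega-C_\ell\,\delta^{1/2}.
\]
Letting $k\to\infty$ and then $\delta\to0$, we get $\int_K\ell(f_\infty)\,d\omega\le\int_K\Re A_\infty\,d\omega$. Thus $\ell(f_\infty)\le\Re A_\infty$ almost everywhere.

Now use a countable dense set of $c$ and countably many $\ell$. We find that, almost everywhere, $|f_\infty|<1$ and $p(f_\infty)\le\Re A_\infty$ for all $c$. By the algebraic identity \eqref{key}, this says
\[
\Re\big(\bar c(1+cf_\infty)^2\Delta_\infty\big)\le0\qquad\text{for all }|c|=1.
\]
The curve $\bar c(1+cf_\infty)^2$ winds around the origin. Hence $\Delta_\infty=0$.
\end{proof}

Where the conclusion holds, $\overline{g_\infty(\bar\lambda)}$ is an analytic continuation of $f_\infty$ across the bands, by Morera's theorem. Suppose moreover that $X_k$ produces a far limit and that its horizontal distance from $\Gamma$ tends to infinity. Then the solution issued from $(1,g_\infty)^T$ has $[v]\ge0$ on $\R^2$. It is therefore the left Weyl solution of the far limit.

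\begin{corollary}\label{amp}
Every far limit has modulus at most one, and its Weyl functions satisfy $f=\bar g$ on the bands. Some vertical ray is monotone on both $D_\pm^{3/4}$.
\end{corollary}

\begin{proof}
Let $K=\limsup_{x,t\to\infty}|q|$ and $b>\max\{1,K/2\}$. Some vertical ray is monotone on $D_\pm^b$. By Lemma~\ref{refl}, the function $f$ of a far limit $q_\infty$ continues to $\C\setminus[-b,b]$ with $|f|\le1$. Put $\lambda=\frac b2(w+1/w)$, $|w|<1$. Lemma~\ref{formula} gives $f=\bar q_\infty w/b+O(w^2)$, so $|q_\infty|\le b$ by the Schwarz lemma. Thus $K\le\max\{1,K/2\}$, which means $K\le1$. We may now take $b=3/4$ in Step~1 and apply Lemma~\ref{refl} again.
\end{proof}

\subsection{Step 3: monotone rays for the gap}

In the gap, \eqref{form} need not have a sign along a ray. It acquires one over long time intervals.

\begin{lemma}\label{rays}
Let $\lambda_0$ be in the gap, $\xi\ge0$ and $\xi\ne2\lambda_0$. Every ray of speed $\xi$ whose initial point has sufficiently large coordinates is monotone on the upper half of a disc about $\lambda_0$.
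\end{lemma}

\begin{proof}
Put $\epsilon=\sgn(\xi-2\lambda_0)$ and $\mathbf e=(\xi,1)$. For a solution $v\neq0$ at $\lambda_0$ define $\nu$ by
\[
d\nu=|v|^2dx-v^*(4\lambda_0-2Q)v\,dt.
\]
The form is closed, by \eqref{form} and continuity in $\lambda$. We claim that in a far limit
\begin{equation}\label{gain}
\pm\epsilon\big(\nu(\pm s\mathbf e)-\nu(0)\big)>0\qquad\text{for large }s.
\end{equation}
Take $\epsilon=1$ and the upper sign. In the other cases one uses whichever of $\psi^\pm$ decays in the direction considered. By \eqref{decay}, $\psi^+$ decays exponentially in the sector $x\ge\xi t$, $t\ge0$. If $v$ is a multiple of $\psi^+$, then $\nu(s\mathbf e)-\nu(0)\to\int_0^\infty|v(x,0)|^2dx>0$. Otherwise $\det(v,\psi^+)\ne0$, so $|v(s\mathbf e)|$ grows exponentially, and
\[
\nu(s\mathbf e)\ge\nu(2\lambda_0s,s)+c|v(s\mathbf e)|^2.
\]
It remains to see that $|v(2\lambda_0s,s)|\le e^{o(s)}$. For nonreal $\lambda$ within distance $r$ of $\lambda_0$, express the transfer matrix through $\psi^\pm$ and use \eqref{ab}. The logarithm of its norm is at most $Crs+Cs^{1/2}+C|\Im\lambda|^{-2}$. The maximum principle in a thin rhombus of arbitrarily small size $r$ gives the required bound. This proves \eqref{gain}.

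Return to $q$. By \eqref{gain} and compactness there are $Y,T,c>0$ with the following property. For each $X$ with $x,t\ge Y$ and each solution $v$ at $\lambda_0$, there are $s_\pm\in[1,T]$ such that
\[
\pm\epsilon\big(\nu(X\pm s_\pm\mathbf e)-\nu(X)\big)\ge c|v(X)|^2.
\]
Consider a segment $\Gamma([t,t'])$ in this region, and let $|v|$ be minimal on it at $\Gamma(t_*)$. Take such steps forward from $t$ and backward from $t'$, stopping within distance $T$ of $t_*$. By Lemma~\ref{transfer},
\[
\epsilon\big(\nu(\Gamma(t'))-\nu(\Gamma(t))\big)\ge c'\int_t^{t'}|v\circ\Gamma|^2-C|v(\Gamma(t_*))|^2\ge\Big(c'-\frac C{t'-t}\Big)\int_t^{t'}|v\circ\Gamma|^2.
\]
For $T_0$ large and $T_0\le t'-t\le2T_0$, the left side is thus a uniformly positive Hermitian form in $v(\Gamma(t))$. The same then holds for $\epsilon\int_t^{t'}v^*(\xi-4\Re\lambda+2Q)v$, taken along $\Gamma$, for all complex $\lambda$ near $\lambda_0$. Now use \eqref{form} and concatenate intervals.
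\end{proof}

\subsection{Step 4: proof of Theorem~\ref{quarter}}

\emph{Eigenvalues of far limits.} Suppose that the far limit along $X_k$ has an eigenvalue $\lambda_0$ in the gap. If $\lambda_0\ne0$, take the partner given by Lemmas~\ref{rays} and~\ref{partner} with $\xi=0$. Near $\lambda_0$ the measures $\mu_{X_k}$ converge weakly to the measure of the far limit, which has an atom at $\lambda_0$. They are carried by a fixed discrete set. So $\lambda_0$ is a zero of the Wronskian, and the atoms at $\lambda_0$ converge. At $\lambda_0$ both bounds \eqref{decay} apply to $\psi^+$:
\begin{equation}\label{loc}
|\psi^+(X,\lambda_0)|\le C\exp\big(-\kappa|x-2\lambda_0t|+C|X|^{1/2}\big),\qquad X\in\mathcal S.
\end{equation}
By \eqref{atom}, $|\psi^+(X_k,\lambda_0)|$ has a positive limit. Hence $x_k=2\lambda_0t_k+O(t_k^{1/2})$, and in particular $\lambda_0>0$.

Let $v$ be a limit point of $\psi^+(X_k+\cdot,\lambda_0)$. By \eqref{atom} and Fatou's lemma, $v$ is an eigenfunction of the far limit. The atom equals both $|v(0)|^2/m$ and $|v(0)|^2/\|v\|_{L^2}^2$. Therefore
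\begin{equation}\label{all}
\|v\|_{L^2}^2=m\ge\int_x^\infty|\psi^+(\cdot,t,\lambda_0)|^2\qquad\text{for all }(x,t)\in\mathcal S.
\end{equation}
In words, all the mass of $\psi^+$ concentrates near $X_k$.

If $\lambda_0=0$, then $x_k/t_k\to0$. Otherwise $x_k\ge2\xi t_k$ along a subsequence for some $\xi>0$, and the same argument with a ray of speed $\xi$ gives $x_k=O(t_k^{1/2})$, a contradiction. In all cases $x_k/t_k\to2\lambda_0$. So a far limit has at most one eigenvalue in the gap.

\emph{Classification.} In this paragraph $q$ denotes a far limit at time zero. By Corollary~\ref{amp}, $F(w)=f(\lambda)$ with $\lambda=\frac12(w+1/w)$ maps the unit disc to itself, and $F=\bar qw+O(w^2)$. It is analytic and unimodular on the circle, except possibly at $\pm1$. On the gap $fg=F(w)/F(\bar w)$, with $w=\lambda-i\kappa$. This equals $1$ at most once, so the monotone function $\arg F$ has finite variation. Hence $F$ is a finite Blaschke product. If its degree is $d$, there are exactly $d-1$ eigenvalues, so $d\le2$.

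Write $F=\bar qw+F_2w^2+F_3w^3+\cdots$. By \eqref{ric},
\[
\bar q_x=-iF_2,\qquad\partial_xF_2=-iF_3-i(1-\rho)\bar q.
\]
If $d=1$, then $q$ is a constant of modulus one. If $d=2$, then $F=w(\bar q+cw)/(1+cqw)$ with $|c|=1$ and $\rho<1$. So $F_2=c(1-\rho)$ and $F_3=-c^2q(1-\rho)$. The two equations give $c_x=0$ and $q_x=i\bar c(1-|q|^2)$. Up to a phase and a translation, $q$ is then $\sol(\cdot\,;\lambda)$ for some $\lambda$. This potential has the eigenvalue $\lambda$, with eigenfunction $(1,i)^T\sech(\kappa x)$, and its energy is $\frac83\kappa^3$.

\emph{The trajectories.} Let $\Lambda$ be the set of nonzero gap eigenvalues of far limits, and fix $\lambda\in\Lambda$. Let $s(t)$ be the maximum of $|\psi^+(\cdot,t,\lambda)|^2$ in $\mathcal S$, attained at $x_\lambda(t)$. By \eqref{loc}, $s$ is continuous. Suppose $s(t_k)$ has a positive limit. Then $x_\lambda(t_k)\to\infty$, and by \eqref{atom} every far limit along $(x_\lambda(t_k),t_k)$ has the eigenvalue $\lambda$. By maximality it is $\sol(\cdot\,;\lambda)$ up to a phase, and \eqref{all} gives $s(t_k)\to m\kappa/2$.

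So the limit points of $s(t)$ form a connected subset of $\{0,m\kappa/2\}$. It is not $\{0\}$, because $\lambda\in\Lambda$. Hence $s(t)\to m\kappa/2$. This proves (i), and \eqref{loc} gives $x_\lambda(t)=2\lambda t+O(t^{1/2})$. By \eqref{all}, the eigenvalue $\lambda$ cannot occur in a far limit with $|x_k-x_\lambda(t_k)|\to\infty$. This proves (ii). The trajectories separate, so lower semicontinuity of the energy gives the bound on $\Lambda$. \qed

\section{The long time analysis near the perturbation}\label{near}

Now $q$ solves \eqref{eq}--\eqref{data}. The previous sections apply to the two functions
\begin{equation}\label{scale}
n_\pm^{-1/2}\,q\big(\pm(R+n_\pm^{-1/2}x),\,t/n_\pm\big).
\end{equation}
A \emph{limit solution} is a locally uniform limit on $\R^2$ of $q(\cdot,t_k+\cdot)$ with $t_k\to\infty$. On each side it gives a near limit.

\subsection{Step 1: reduction to local convergence}

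\begin{lemma}\label{assemble}
If every limit solution has the form $e^{i\alpha}u$, with $\alpha$ constant and $u$ one fixed stationary state, then $q$ resolves with core $u$.
\end{lemma}

\begin{proof}
Theorem~\ref{quarter} provides the moving solitons on both sides. By the energy bound their $|\lambda_j|$ are bounded away from zero. To find the black solitons on the right, choose $\delta>0$ and $R'$ with $\inf|\lambda_j|>\delta$ and $\inf_{x\ge R'}|u|>\delta$. If $x_k\ge R'$, $t_k\to\infty$ and $|q(x_k,t_k)|\le\delta$, then $x_k\to\infty$, and each corresponding limit is a black soliton. So for large $t$ the set $\{x\ge R':|q|\le\delta\}$ splits into clusters of bounded diameter and diverging mutual distances. Near each of them $q$ approaches a black soliton, and their number is bounded by the energy. Each cluster contributes the same positive amount, up to $o(1)$, to the continuous function $t\mapsto\int_{R'}^\infty(\delta-|q|)_+dx$. Their number is therefore eventually constant. We take the minimum points of $|q|$ in the clusters as positions, and argue likewise on the left. The three properties listed after \eqref{res} follow from Theorem~\ref{quarter} and lower semicontinuity of the energy.

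Let $N(t)$ grow so slowly that $\sum_{j\le N(t)}\exp(-\kappa_jd(t))\to0$, where $d(t)$ is the least distance between the points $0,x_1(t),\dots,x_{N(t)}(t)$. Let $S(x,t)$ be $u(x)$ times the product in \eqref{res}. Given any $y_k\in\R$ and $t_k\to\infty$, the functions $q(y_k+\cdot,t_k)$ and $S(y_k+\cdot,t_k)$ converge along a subsequence to limits which differ by a constant phase. This follows from the hypothesis and Theorem~\ref{quarter}, noting that a factor whose index tends to infinity becomes locally constant.

Put $Z=\chi*(q\bar S)$, with $\chi\ge0$ a smooth bump function of $x$. Along each such subsequence, $Z$ converges in $C^1_{loc}$ to that phase times a positive function. Hence $Z$ has no zeros for large $t$, and $\vartheta=\arg Z$ has the required properties.
\end{proof}

\subsection{Step 2: proof of Theorem~\ref{generic}}

\begin{lemma}\label{smooth}
Every near limit satisfies $|\partial_x^lq|\le C_l(E)$ on $[2,3]\times\R$, for all $l$.
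\end{lemma}

\begin{proof}
Choose $b=b(E)\ge1$ such that the original solution has modulus at most $2b$. Apply Lemma~\ref{refl} to the vertical ray $x=1$. For $x\ge1$, the function $f$ of the near limit continues as $\overline{g(\bar\lambda)}$ to the complement of the half strip $\{|\Re\lambda|\le b,\ \Im\lambda\le0\}$. Here $|g|\le1$ and $g_x=2i\lambda g-iq-i\bar qg^2$.

At a fixed time let $\hat g$ solve the same equation with $\hat g=0$ at $x=1$. By \eqref{form}, it is analytic and bounded by one in all of $\C^+$. Subtracting the equations gives $|g-\hat g|\le Ce^{-2\Im\lambda}$ for $2\le x\le3$. In the lower half plane, use a cutoff in $\Re\lambda$ to replace $f$ by $\overline{\hat g(\bar\lambda)}$ near the half strip. Cut the result off in a large disc. We obtain a bounded smooth function on $\C$, equal to $f$ for large $\lambda\in\C^+$, whose $\bar\partial$ derivative is $O(e^{-|\lambda|})$ and is supported near the half strip. By Liouville's theorem it is the Cauchy transform of that derivative. So $f\sim\sum_{l\ge1}f_l\lambda^{-l}$ as $\lambda\to i\infty$, with bounds depending only on $E$ and the order. By \eqref{ric}, $f_1=\bar q/2$ and
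\[
\partial_xf_l=-2if_{l+1}+iq\sum_{0<j<l}f_jf_{l-j}.
\]
The lemma follows by induction.
\end{proof}

Let $I_\pm$ be the intervals corresponding to $[2,3]$ under \eqref{scale}. Let $\mathcal A(G,E)$ be the set of solutions of \eqref{eq} on $\R^2$ with $\sup_tE(q(t))\le E$ which satisfy on $I_\pm\times\R$ the bounds furnished by Lemma~\ref{smooth}. By the equation, all their mixed derivatives are bounded there too. This set is invariant under time translation, and every limit solution belongs to it for some integer $E$.

For $|x_0|<R$ and $\varepsilon>0$, let $\mathcal U(E,x_0,\varepsilon)$ be the set of $G\in\mathcal G$ such that
\[
|\rho(x_0,t)-\rho(x_0,0)|<\varepsilon\qquad\text{for all }q\in\mathcal A(G,E)\text{ and }0\le t\le1.
\]

\begin{lemma}\label{dense}
$\mathcal U(E,x_0,\varepsilon)$ is open and dense in $\mathcal G$.
\end{lemma}

\begin{proof}
The complement is closed, by compactness of solutions with bounded energy. For density, fix $G$, an integer $l\ge0$ and an integer $s>3l+3$. Let $\delta_N\ge0$ be a standard mollifier supported in $|x-x_0|\le N^{-3}$, and put
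\[
G_N(x,\rho)=G(x,\rho)+N^{-s}\delta_N(x)\cos(N\rho).
\]
Then $G_N\to G$ in $C^l$. It suffices to reach a contradiction from the existence, for all large $N$, of $q_N\in\mathcal A(G_N,E)$ violating the inequality.

Let $\chi(x)$ be a compactly supported cutoff, equal to one between $I_-$ and $I_+$, with $\chi'$ supported in $I_-\cup I_+$. For $\theta\in C_0^\infty(\R)$, the function $v=\theta(t)\chi(x)q_N$ solves $iv_t+v_{xx}=H=H^0+H^1$, where
\begin{align*}
H^0&=\theta\chi\big(2(\rho_N-n)+G(x,\rho_N)\big)q_N+i\theta'\chi q_N+\theta(2\chi'\partial_xq_N+\chi''q_N),\\
H^1&=N^{-s}\delta_N\,\theta\,q_N\cos(N\rho_N).
\end{align*}
Its Fourier transform in $t$ satisfies $\hat v_{xx}-\tau\hat v=\hat H$ and has fixed compact support in $x$. Use the decaying Green function for $\tau>1$, and variation of constants from the left for $\tau\le1$. This gives the first of the relations
\begin{equation}\label{fourier}
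\sup_x|\hat v(x,\tau)|\le\frac C{(1+|\tau|)^{1/2}}\int|\hat H(x,\tau)|\,dx,\qquad
\int e^{ik(x-x_0)}\hat H(x,-k^2)\,dx=0.
\end{equation}
The second follows by integration by parts, and expresses the absence of radiation.

By the first relation, $\sup_x\|v\|_{H_t^{r+1/2}}\le C\int\|H\|_{H^r_t}\,dx$. The maps $q\mapsto N^{-s}q\cos(N|q|^2)$ are locally bounded in $C^s$, so they preserve bounded sets of $H^r_{loc}\cap L^\infty$ for $r\le s$. Induction on $r=0,\frac12,\dots,s$ shows that $q_N(x,\cdot)$ is bounded in $H^{s+1/2}_{loc}$, uniformly in $N$ and in $x\in\operatorname{supp}\chi$. Since $G$ is smooth, $H^0$ is then bounded in $L^1_xH^{s+1/2}_t$.

Fix $A>1$ and take the $L^2$ norm of the second relation over $\tau=-k^2\in[-AN,-N/A]$. The contribution of $H^0$ is $O(N^{-s-1/2})$. On the support of $\delta_N$, the energy bound gives $|q_N(x,t)-q_N(x_0,t)|\le CN^{-3/2}$. So there $e^{ik(x-x_0)}$ and $q_N\cos(N\rho_N)$ differ from their values at $x_0$ by $O(N^{-1/2})$. For $h_N=\theta q_N\cos(N\rho_N)|_{x=x_0}$ we conclude that
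\begin{equation}\label{silent}
\|\hat h_N\|_{L^2(-AN,-N/A)}=O(N^{-1/2}).
\end{equation}

Along a subsequence, $q_N(x_0,\cdot)\to q_*$ in $C^2_{loc}$, and $\rho_*=|q_*|^2$ is not constant. Choose $A$ and $\theta\not\equiv0$ so that $2/A<|\rho_*'|<A/2$ on an interval containing $\operatorname{supp}\theta$. Let $m$ be a smooth function supported in $[-A,-1/A]$ and equal to one on $[-A/2,-2/A]$. Taylor's formula in the convolution defining $m(-i\partial_t/N)$ gives, in $L^2$,
\[
m(-i\partial_t/N)\big(\theta q_Ne^{\pm iN\rho_N}\big)=m(\pm\partial_t\rho_N)\,\theta q_Ne^{\pm iN\rho_N}+o(1).
\]
One of the factors $m(\pm\partial_t\rho_N)$ is one and the other is zero. So $\|m(-i\partial_t/N)h_N\|_{L^2}\to\frac12\|\theta q_*\|_{L^2}>0$, contradicting \eqref{silent}.
\end{proof}

Let $G$ belong to $\mathcal U(E,x_0,\varepsilon)$ for all integer $E$ and all rational $x_0,\varepsilon$. Then for every limit solution $q$, the density $\rho$ is independent of $t$ on $[-R,R]$.

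\emph{Limit solutions are stationary.} We use unique continuation from a vertical strip. Suppose that $w$ is bounded, $w_x\in L^\infty_tL^2_x$, $|iw_t+w_{xx}|\le C|w|$, and $w=0$ on a strip $I\times\R$. Then $w=0$. Indeed, for $v$ supported in a bounded strip with $|x-x_1|\ge1$, the commutator of the symmetric and antisymmetric parts of the conjugated operator gives the Carleman inequality
\[
32\beta^3\|e^{\beta(x-x_1)^2}v\|_{L^2}^2\le\|e^{\beta(x-x_1)^2}(iv_t+v_{xx})\|_{L^2}^2.
\]
Apply it to the part of $w\sech t$ on one side of $I$, cut off before a distant point $x_1$ on that side, and let $\beta\to\infty$.

In particular $\rho>0$ on some interval $I\subset[-R,R]$. The induction in Lemma~\ref{dense}, without the term $H^1$, shows that $q$ is smooth in $t$ there. Write $q=\sqrt{\rho(x)}\,e^{i\phi}$. Conservation of mass gives $J=J(t)$, and \eqref{eq} gives
\[
\phi_x=J/\rho,\qquad\phi_t=W(x)-J^2/\rho^2
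\]
with $W$ independent of $t$. Comparing two points of $I$, we get $J'=c_1+c_2J^2$ with constant coefficients. So $J$ is monotone. By conservation of mass and \eqref{MP}, $|\int_0^TJ\,dt|\le C(1+|T|)^{1/2}$ for $T\in\R$. Hence $J=0$, and $\phi_t$ is a constant $\mu$ on $I\times\R$.

Unique continuation applied to $q(x,t+s)-e^{i\mu s}q(x,t)$ shows that $q=e^{i\mu t}q(x,0)$ on $\R^2$. Letting $x\to\infty$ gives $\mu=0$. Since $J=0$, $q$ is a constant phase times a stationary state.

\emph{Only one state occurs.} Up to sign, a stationary state satisfies $u'=n_+-u^2$ for $x\ge R$. It is therefore determined by $p=u(R)$. It also satisfies one of the conditions
\begin{equation}\label{shoot}
u'(-R)=\pm\big(n_--u(-R)^2\big).
\end{equation}
Fix $p$ and the sign. The set of $G$ for which the stationary equation with data $(p,n_+-p^2)$ at $R$ has a solution on $[-R,R]$ is open. On this set, the derivative of the defect in \eqref{shoot} in a direction $V(x)\in\mathcal G$ is $\int Vuy\,dx$, where $y$ is a nontrivial solution of the linearized equation. This is nonzero for suitable $V$. So the set of $G$ for which \eqref{shoot} holds is nowhere dense.

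Remove the closures of these sets for all rational $p$, and let $\mathcal G_n$ be the remaining dense $G_\delta$ set. For $G\in\mathcal G_n$, the limit points of $|q(R,t)|$ form a connected set of irrational numbers, hence a single point. This leaves at most two stationary states up to phase. The set of local limits of $q(\cdot,t)$ is connected, so only one occurs. Lemma~\ref{assemble} completes the proof. \qed

\subsection{Step 3: no net exchange of momentum}

The next lemma improves \eqref{MP} for near limits. We use the normalization of Section~\ref{far}.

\begin{lemma}\label{drift}
Let $q$ be a near limit. Suppose that $q(\cdot,t_k^+)$ and $q(\cdot,t_k^-)$ converge locally uniformly to functions which differ by a constant phase. Then $P(x,t_k^+)-P(x,t_k^-)\to0$ for each $x$.
\end{lemma}

\begin{proof}
Since $P_x=J$, it suffices to treat one point $x=y$. Choose $y$ to the right of the ray in Corollary~\ref{amp}, such that the $t$--equation holds on $x=y$. Write $f(t)=f((y,t),\cdot)$. Each $f(t)$ is a limit as in Lemma~\ref{refl}. In $\C^+$, the limits of $f(t_k^\pm)$ differ by a constant phase. We first describe the convergence on $\R$.

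\emph{The bands.} The functions $f(t)$ continue analytically across the bands with $|f|\le1$, so $f(t_k^\pm)$ converge pointwise there. Moreover $\Re a\ge(1-|f|^2)^{-1}$ there, and harmonic measure of $D_\pm^{3/4}$ has density at least $c|s|^{-3}$ on the bands. So $\log(1-|f(t)|^2)$ is bounded in $L^3(|s|^{-3}ds)$. Since $|s|/|\zeta|\in L^{3/2}(|s|^{-3}ds)$, we obtain
\begin{equation}\label{bands}
\int_{|s|>1}\Big|\log\frac{1-|f(t_k^-)|^2}{1-|f(t_k^+)|^2}\Big|\,\frac{ds}{s^2|\zeta|}\longrightarrow0.
\end{equation}

\emph{The gap.} For any partner built on a vertical ray, \eqref{atom} and \eqref{loc} show that the atoms of $\mu_{(x,t)}$ at nonzero points tend to zero as $t\to\infty$ with $x$ fixed. In the near limit, $a$ therefore has no such poles.

Apply this first to $D_\pm^{3/4}$. We get $fg\ne1$ for $3/4<|\lambda|<1$. Both arguments increase, so $\arg f$ varies by at most $2\pi$ on each of these two intervals. With Lemma~\ref{boundary}(b), the variation of $\arg f(t)$ on the whole gap is bounded in $t$.

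Next let $\lambda_0\ne0$ be in the gap, and use a vertical ray $x=Y\ge y$ from Lemma~\ref{rays}. Near $\lambda_0$, the positive harmonic function $\Re a$ vanishes on $\R$ and is bounded at an interior point. Hence $1-|f|^2\le4\Re a\le C\Im\lambda$ at $x=Y$. By \eqref{form} a bound of the same form holds at $y$. So $\partial_\lambda\arg f(t)$ is bounded near $\lambda_0$, uniformly in $t$. Thus $f(t_k^\pm)$ converge locally uniformly on $(-1,0)$ and on $(0,1)$.

\emph{The trace formula.} By \eqref{lax},
\[
F_k(\lambda):=\Big[\log\psi_2^+(y,t)+2i\lambda\zeta t\Big]_{t_k^-}^{t_k^+}
=\int_{t_k^-}^{t_k^+}\Big(-\frac{2i\lambda}z-i\eta+(2i\lambda q+q_x)f\Big)dt.
\]
So $|F_k/\zeta|\le C_k(1+|\zeta|^{-1})$ in $\C^+$, and $\Re(F_k/\zeta)$ is the Poisson integral of its boundary values.

On the bands, $2\Re F_k$ is the logarithm in \eqref{bands}. On the gap, $\psi_1^+\psi_2^+$ has constant argument, so $-2\Im F_k$ is the increment of $\arg f$. Put $c_k=\frac12\Im(F_k(\frac12)+F_k(-\frac12))$. By the above, $\Im F_k(s)-c_k$ is uniformly bounded on the gap and converges, along a subsequence, to a multiple of $\sgn s$. At $\lambda=i\tau$ the Poisson kernel is even, and the Poisson integral of $1_{(-1,1)}/\kappa$ is $\Re(i/\zeta)$. Therefore
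\[
\Im F_k(i\tau)=c_k+o(1)\qquad\text{for each fixed }\tau>0.
\]

On the other hand, $\zeta$ and $z$ are imaginary at $i\tau$. Put $p_k=P(y,t_k^+)-P(y,t_k^-)$. The increment of $qh+\eta/(2z)$ tends to zero, so Lemma~\ref{formula} gives
\[
\Im F_k(i\tau)=\frac{p_k}{2|\zeta z|}+o(1)+O(\tau^{-3}),
\]
with the last term uniform in $k$. Here $|\zeta z|\sim2\tau^2$. Comparing $\tau$ and $2\tau$, we find $\limsup|p_k|\le C/\tau$ for every large $\tau$. As we could have started from any subsequence, $p_k\to0$.
\end{proof}

\subsection{Step 4: proof of Theorem~\ref{step}}

By reflection we may assume that $n$ increases. Minimize $E$ over real functions. Replacing $u$ by $|u|$ and truncating to $[n_-^{1/2},n_+^{1/2}]$ does not increase $E$. So there is a minimizer $\varphi$ with values in that interval, and $\varphi''=2(\varphi^2-n)\varphi$. The function $\gamma=\varphi'/\varphi\in H^1$ satisfies $\gamma'+\gamma^2=2(\varphi^2-n)$, and hence
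\[
-(\varphi^2\gamma')'+4\varphi^4\gamma=2\varphi^2n'.
\]
The right side is a nonzero positive measure and the Green function is positive. Thus $\gamma>0$ on $\R$.

Let $q$ be a limit solution. Put $w=q/\varphi$ and $r=|w|^2$. Then
\[
iw_t+w_{xx}+2\gamma w_x-2\varphi^2(r-1)w=0.
\]
The local momentum law for this equation, justified by mollifying in $x$, reads
\begin{equation}\label{morawetz}
\begin{gathered}
\partial_t\frac J{\varphi^2}+\partial_x\Big(2|w_x|^2-\tfrac12r_{xx}-\gamma r_x+\varphi^2(r^2-1)\Big)=-\mathcal D,\\
\mathcal D=2\gamma\big(2|w_x|^2+\varphi^2(r-1)^2\big)\ge0.
\end{gathered}
\end{equation}
Let $P_\pm$ be the momentum potentials on $\pm x\ge R$, in the original variables, so that $\partial_xP_\pm=J$. Define
\[
\mathcal P(t)=\int_\R J\Big(\frac1{\varphi^2}-\frac{1_{x>R}}{n_+}-\frac{1_{x<-R}}{n_-}\Big)dx-\frac{P_+(R,t)}{n_+}+\frac{P_-(-R,t)}{n_-}.
\]
The weight in the integral lies in $L^2$. Test \eqref{morawetz} with a cutoff which falls from one to zero on $Y\le|x|\le Y+1$, and let $Y\to\infty$. The flux terms, and the time increments of $P_\pm$ near $\pm Y$, tend to zero by dominated convergence. Hence
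\[
\int_{t_1}^{t_2}\!\!\int_\R\mathcal D\,dx\,dt=\mathcal P(t_1)-\mathcal P(t_2).
\]

By \eqref{MP}, the right side is at most $C(1+t_2-t_1)^{1/2}$. So there are $t_k^\pm\to\pm\infty$ with $\int\mathcal D(x,t_k^\pm)\,dx\to0$. Since $\gamma>0$, along a subsequence $q(\cdot,t_k^\pm)\to e^{i\alpha_\pm}\varphi$ locally uniformly, and $J(\cdot,t_k^\pm)\rightharpoonup0$ in $L^2$. Lemma~\ref{drift}, applied on both sides, now gives $\mathcal P(t_k^-)-\mathcal P(t_k^+)\to0$.

Therefore $\mathcal D=0$ on $\R^2$. So $w_x=0$ and $|w|=1$, and by its equation $w$ is constant. Every limit solution is thus a constant phase times $\varphi$, and Lemma~\ref{assemble} applies. \qed

\appendix
\section{Global existence}\label{app}

Let $\tilde q$ be a mollification of $q_0$. Then $\tilde q$ is bounded, $\tilde q'\in H^\infty(\R)$ in the Sobolev sense, $|\tilde q|^2-n\in L^2$ and $q_0-\tilde q\in H^1$. For $v=q-\tilde q$, equation \eqref{eq} becomes
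\[
iv_t+(\partial_x^2+2n)v=\Big[2|q|^2q-2|\tilde q|^2\tilde q+G(x,|q|^2)q\Big]+\Big[2(|\tilde q|^2-n)\tilde q-\tilde q''\Big].
\]
The linear group is bounded on its form domain $H^1$. The first bracket is a locally Lipschitz function of $v$ in $H^1$. The second is a fixed element of $L^2$, so its Duhamel integral is continuous in $H^2$. The contraction principle gives a unique local solution $v\in C_tH^1$. The usual regularization shows that
\[
E(q)+\int_{-R}^R\int_0^{|q|^2}G(x,s)\,ds\,dx
\]
is conserved. The second term is $O(1+E(q)^{1/2})$, so $E(q)$ and $\|q\|_{L^\infty}$ remain bounded. Then $\|v\|_{L^2}$ grows at most exponentially, and the solution is global.

\end{document}
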